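# Stability of free expansion for elastic bodies surrounded by vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three-dimensional compressible elastodynamics for a bounded body with a traction-free boundary, without damping or symmetry. The stored energy is asymptotically homogeneous of any negative degree. We prove that every global solution whose velocity converges in $C^1$ to an embedding at which the elasticity tensor is coercive is nonlinearly stable. This gives the stability of Sideris's expanding elastic balls under nonradial perturbations, and open sets of global classical solutions for bodies of every shape. For large shear modulus we also construct expanding and collapsing separable motions of an arbitrary body. Finally, we show that a boundary layer can form at infinite time, so that uniform Sobolev bounds fail in general.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected open set with smooth boundary and outer normal $n$. Let $W$ be a smooth function on $GL_+=\{F\in\mathbb R^{3\times3}:\det F>0\}$. The motion $x(t,y)$ of a hyperelastic body surrounded by vacuum satisfies
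$$
x_{tt}=\operatorname{div}W'(Dx)\quad\text{in }\Omega,\qquad W'(Dx)\,n=0\quad\text{on }\partial\Omega. \tag{1.1}
$$
Here $D$ and $\operatorname{div}$ act in $y$, and primes denote derivatives in the matrix variable. We call $W$ *objective* if $W(OF)=W(F)$, and *isotropic* if $W(FO)=W(F)$, for all $O\in SO(3)$.

### 1.1 Previous results

Problem (1.1) is locally well posed under a coercivity condition (Koch [Ko]). The global small-data theory in $\mathbb R^3$ [S1, Ag] relies on dispersion, which a bounded body lacks.

Sideris [S3] constructed radial separable solutions $x=a(t)\varphi(y)$ of (1.1) on a ball, for objective isotropic $W$ that are homogeneous of degree $h$ and have large shear modulus. They expand forever if $h<0$ and collapse to a point if $h>3$. Calogero [C] and Jang and Leslie [JL1] constructed radial separable solutions with self-gravitation, where $h=-1$.

The only stability theorem I know for such motions is that of Jang and Leslie [JL2]. It treats radial zero-energy perturbations of self-gravitating balls with $a(t)\sim t^{2/3}$. They leave open nonradial stability and the stability of their other separable motions.

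For gases, where the density vanishes at the boundary, the affine motions of [S2] are stable without symmetry (Hadžić and Jang [HJ], Shkoller and Sideris [SS]). To my knowledge, no corresponding result was known for the solid problem (1.1).

### 1.2 Setting

A continuous field $A$ on $\overline\Omega$ of symmetric bilinear forms on $\mathbb R^{3\times 3}$ is *coercive* if, for some $c,C>0$,
$$
\int_\Omega A[Du,Du]\ge c\|Du\|_{L^2}^2-C\|u\|_{L^2}^2\qquad\text{for all }u\in H^1(\Omega;\mathbb R^3). \tag{1.2}
$$
This is the usual hypothesis of the local theory. A map $\varphi\in C^1(\overline\Omega;\mathbb R^3)$ is *$W$-admissible* if it is injective, $\det D\varphi>0$, and $W''(D\varphi)$ is coercive. Admissibility persists under uniformly small changes of $D\varphi$.

A *solution* of (1.1) belongs to $\bigcap_{j=0}^6C^j_tH^{6-j}$ and is $W$-admissible at each time. The set $\mathcal D$ of *data* consists of the pairs $(x_0,x_1)\in H^6\times H^5$ with $x_0$ admissible that satisfy the compatibility conditions
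$$\partial_t^j\big(W'(Dx)n\big)\big|_{t=0}=0\quad\text{on }\partial\Omega,\qquad 0\le j\le4,$$
with time derivatives computed from the equation. We give $\mathcal D$ the metric of $H^5\times H^4$.

Our constitutive hypothesis concerns only large dilations.

**(H)** There are $h<0$, $\kappa>0$ and a smooth function $W_\infty$, homogeneous of degree $h$, such that
$$W^t(G):=t^{-h}W(tG)=W_\infty(G)+O(t^{-\kappa})\qquad(t\to\infty)$$
in every $C^k$ norm on compact subsets of $GL_+$. If $W$ is homogeneous, we put $\kappa=\infty$.

**Definition.** A *free expansion* is a solution on $[0,\infty)$ whose velocity $x_t(t)$ converges in $C^1(\overline\Omega)$ to a $W_\infty$-admissible map $v_\infty$.

This definition involves no smallness, no rate of convergence, and no uniform bound on higher derivatives.

### 1.3 Results

**Theorem 1 (every free expansion is stable).** *Assume (H). Let $\bar x$ be a free expansion and let $\varepsilon>0$. There is a neighbourhood in $\mathcal D$ of the data of $\bar x$ in which all data generate free expansions $x$ satisfying*
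$$\sup_{t\ge0}\|x_t(t)-\bar x_t(t)\|_{C^1}<\varepsilon .$$
*Moreover, every free expansion satisfies $\|x_t(t)-v_\infty\|_{C^1}=O(t^{-\sigma})$ for all $\sigma<\min\{1,|h|/4,\kappa\}$.*

**Corollary 2 (Sideris's expanding balls).** *Fix $h<0$ and $M_0>0$, and let $\Omega$ be the unit ball. Let $W\ge0$ be objective, isotropic and homogeneous of degree $h$, with $W(I)=1$. Let*
$$\beta=\frac{d^2}{du^2}W\big(\operatorname{diag}(u^{2/3},u^{-1/3},u^{-1/3})\big)\Big|_{u=1}$$
*be its shear parameter, and assume that $|W'''(F)|\le M_0\beta$ for $|F-I|\le\frac12$. If $\beta$ is large enough in terms of $h$ and $M_0$, the motions of [S3, Theorem 10.1] are free expansions for all $a(0)>0$ and $\dot a(0)\in\mathbb R$. They are therefore globally stable without symmetry.*

Sideris assumes the third-derivative bound only along radial deformation gradients. Those values do not determine $W''$, so the nonradial problem needs a hypothesis in the other directions. Ours holds for the model material [S3, (1.1)].

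The limit of a free expansion necessarily satisfies $W_\infty'(Dv_\infty)n=0$. Up to approximation, this is the only restriction on smooth admissible shapes.

**Theorem 3 (existence).** *Assume (H). Let $\varphi\in C^\infty(\overline\Omega)$ be $W_\infty$-admissible, with $W_\infty'(D\varphi)n=0$ on $\partial\Omega$. For every $\varepsilon>0$ there is a smooth free expansion with $\|v_\infty-\varphi\|_{C^1}<\varepsilon$. In particular, a nonempty open subset of $\mathcal D$ generates global solutions.*

For example, let $J=\det F$, $-3<h<0$, $\beta>0$, and
$$W=J^{-2}-2J^{-1}+\beta J^{h/3}\big(J^{-2/3}|F|^2-3\big).$$
This energy is not scale invariant, and it has a natural state: it is minimal exactly on $SO(3)$. Its last term is $W_\infty$. By (2.2) below, $\varphi(y)=y$ satisfies the hypotheses of Theorem 3 for every $\Omega$ and every $\beta>0$.

Write $E^\circ$ for the trace-free symmetric part of a matrix $E$.

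**Theorem 4 (separable motions of any body).** *Let $h<0$ or $h>3$. Let $W_0\ge0$ be smooth, objective and homogeneous of degree $h$, with $W_0(I)=0$ and $W_0''(I)[E,E]\ge c|E^\circ|^2$ for some $c>0$. Let $W=(\det F)^{h/3}+\beta W_0$. For every $\Omega$ and all sufficiently large $\beta$, problem (1.1) has separable solutions $a(t)\varphi(y)$ with arbitrary $a(0)>0$ and $\dot a(0)$.*

*(a) If $h<0$, they are free expansions, hence stable.*

*(b) If $h>3$, they collapse to a point in finite time. The data whose solutions collapse to a point form a nowhere dense subset of $\mathcal D$.*

The last theorem shows that convergence at the level of $C^1$ cannot in general be upgraded to convergence in high norms.

**Theorem 5 (boundary layer).** *Let $W$ be homogeneous of degree $h<0$.*

*(a) For every free expansion, $x(t)/t$ is bounded in $C^{1,\alpha}(\overline\Omega)$ for $t\ge1$ whenever $0<\alpha<\min\{\frac12,\frac4{|h|}\}$.*

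*(b) If $W$ is objective and $h<-4$, the solution in Theorem 3 can be chosen so that*
$$\limsup_{t\to\infty}\ t^{\,2-\alpha|h|/2}\,\|x(t)/t\|_{C^{1,\alpha}}>0\qquad\text{for all }0<\alpha\le1 .$$

*Thus $x/t$ can be unbounded in $C^2$, and the exponent $4/|h|$ in (a) is sharp for $h\le-8$.*

Self-gravitation is not treated here. Nor do we determine the later behaviour of perturbations of the collapsing solutions.

### 1.4 Method

The proofs for gases propagate uniform weighted Sobolev bounds for the rescaled flow map. By Theorem 5, a uniform bound on $x/t$ in $H^4(\Omega)$ is false in general for (1.1).

We work instead at the scale $s\sim t^{h/2}$, which is the material distance that sound can still travel after time $t$. We use uniformly local norms, in the sense of Kato [Ka], on balls of radius $s$. Localization to such a horizon is familiar from cosmology [R].

Shrinking the balls costs a factor $s^{-3/2}$ in $L^2$ estimates. We recover it by commuting the equation with a particular fourth-order operator in time. This preserves the boundary condition up to quadratic terms and gains a factor $s^3$. Space derivatives then come from elliptic regularity, as in the local theory. The resulting estimate needs smallness only in $L^\infty$, which is why it applies to every free expansion.

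## 2. Standard tools

**(L) Local theory** ([Ko]; see also [AOS, §4]). Let $V(t,y,F)$ and $g(t,y)$ be smooth, let $m\ge6$, and consider
$$x_{tt}=\operatorname{div}V'(t,y,Dx)+g,\qquad V'(t,y,Dx)n=0 .$$
Compatible data in $H^m\times H^{m-1}$, with $\det Dx_0>0$ and $V''$ coercive, generate a unique local solution in $\bigcap_jC_t^jH^{m-j}$. It extends past a finite time if, up to that time, its second derivatives in $(t,y)$ are bounded, $Dx$ stays in a compact subset of $GL_+$, and $V''$ stays uniformly coercive. In particular, smooth data compatible to all orders give smooth solutions.

**(E) Elliptic estimate.** Let $\mathcal O=s^{-1}\Omega$ with $0<s\le1$. Let $\mathcal O_1\subset\mathcal O_2$ be its intersections with concentric balls of radii $r$ and $2r$. Let $A\in H^3(\mathcal O_2)$ satisfy (1.2) for functions in $H^1(\mathcal O)$ supported in the larger ball. Suppose that, in that ball, $\operatorname{div}(ADu+R)=g$ in $\mathcal O$ and $(ADu+R)n=0$ on $\partial\mathcal O$. Then, for $k=1,2,3$,
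$$
\|u\|_{H^{k+1}(\mathcal O_1)}\le C\big(\|g\|_{H^{k-1}(\mathcal O_2)}+\|R\|_{H^k(\mathcal O_2)}+\|u\|_{L^2(\mathcal O_2)}\big). \tag{2.1}
$$
The constant is independent of $s$ and of the centre, because dilation only improves the bounds on boundary charts.

This is the classical difference-quotient estimate [Mc, Ch. 4]. Coefficients in $H^3$ suffice because the commutator terms $D^iA\,D^{k+1-i}u$, $1\le i\le k$, are bounded in $L^2$ by $C\|A\|_{H^3}\|u\|_{H^k}$. We use (2.1) only on all of $\Omega$, or locally with constant $A$.

**(K) Conformal Korn inequality** [D]. On a bounded connected Lipschitz domain in $\mathbb R^3$,
$$\|u\|_{H^1}^2\le C\big(\|(Du)^\circ\|_{L^2}^2+\|u\|_{L^2}^2\big). \tag{2.2}$$
The solutions of $(Du)^\circ=0$ form the ten-dimensional Lie algebra of the Möbius group.

We also need continuous dependence in the following form.

**Lemma 2.1.** *Let $\bar x$ be a solution on $[0,T]$. If data in $\mathcal D$ lie at a sufficiently small distance $d$ from those of $\bar x$, their solution $x$ exists on $[0,T]$. Moreover, the functions $u_j=\partial_t^j(x-\bar x)$ satisfy*
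$$U(t):=\|u_0\|_{H^4}+\sum_{j=1}^5\|u_j\|_{H^{5-j}}\le C_Td .$$

*Proof.* The equation gives $U(0)\le Cd$. While $U$ is small, $x$ is admissible, $A=W''(Dx)$ is uniformly coercive and bounded in $H^3$, and $\partial_tA$ is bounded. For $1\le j\le4$,
$$u_{j+2}=\operatorname{div}(ADu_j+R_j),\qquad (ADu_j+R_j)n=0,$$
where $R_j=\partial_t^j\big(W'(Dx)-W'(D\bar x)\big)-ADu_j$.

Each term of $R_j$ and $\partial_tR_j$ is a product of an $H^3$ coefficient and factors $Du_i$ with $i\le j$ or $\partial_t^iD\bar x$ with $i\le j+1$. Each term contains a factor $Du_i$ or a difference of coefficients. All factors lie in $H^{4-j}$, and all but at most one lie in $H^2$. Hence
$$\|R_j\|_{H^{4-j}}+\|\partial_tR_j\|_{H^{4-j}}\le CU.$$

Put $L(t)^2=d^2+\int_0^tU^2$. Integration in time bounds $\|R_j\|_{H^{4-j}}$, $\|u_j\|_{L^2}$ ($j\le 4$) and $\|u_0\|_{H^4}$ by $CL$. Also
$$\frac d{dt}\int\big(|u_5|^2+A[Du_4,Du_4]+2R_4:Du_4\big)=\int\big(\partial_tA[Du_4,Du_4]+2\partial_tR_4:Du_4\big)\le CU^2 .$$
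Coercivity gives $\|u_5\|_{L^2}+\|u_4\|_{H^1}\le CL$. Applying (2.1) successively to $u_3,u_2,u_1$ gives $U\le CL$. Gronwall's inequality and (L) finish the proof. ∎

## 3. The main estimate

### 3.1 Variables

Put $b=2/|h|$, fix $t_0>0$, and set
$$t=t_0e^{b\tau},\qquad s=b\,t^{h/2}=s_0e^{-\tau},\qquad x=t\psi,\qquad \partial=\partial_\tau,\qquad\nabla=sD .$$
We have $\partial(\partial+b)\psi=b^2t\,x_{tt}$ and $W'(tG)=t^{h-1}(W^t)'(G)$. Thus (1.1) is the case $V=W^t$, $f=0$ of
$$
\partial(\partial+b)\psi=s^2\operatorname{div}\Sigma+sf,\qquad\Sigma n=0,\qquad\Sigma=V'(\tau,y,D\psi). \tag{3.1}
$$
We allow general smooth $V(\tau,y,G)$ and $f(\tau,y)$ in order to construct solutions later. Returning to $(t,x)$ shows that (L) applies to (3.1).

Our unknowns are
$$
G=D\psi,\qquad\Gamma=\partial G=b\Big(Dx_t-\frac{Dx}t\Big),\qquad q=\frac{\partial(\partial+b)\psi}{s}=\frac{b^2t}{s}\,x_{tt}. \tag{3.2}
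$$
They satisfy the second and third of the identities
$$
\nabla\partial=(\partial+1)\nabla,\qquad(\partial+b)\Gamma=\nabla q,\qquad q=\nabla\cdot\Sigma+f . \tag{3.3}
$$

### 3.2 Norms

Functions will be defined for $-1\le\tau\le T$. For $0\le\tau\le T$ and $y_0\in\overline\Omega$, let
$$Z(\tau,y_0)=[\tau-1,\tau]\times\big(\Omega\cap B(y_0,s(\tau))\big).$$
**Norms on this cylinder are always computed in the rescaled space variable $(y-y_0)/s(\tau)$.** In that variable, $\nabla$ is the gradient multiplied by an exponential function of time with values in $[1,e]$.

Let $Y$ be a space-time Sobolev space $H^k$, or a mixed space $L^2H^k$ or $L^2L^r$ with time listed first. Given $\gamma>0$, put
$$\|g\|_{Y,\tau}=\sup_{y_0}\|g\|_{Y(Z(\tau,y_0))},\qquad[g]_Y=\sup_{0\le\tau\le T}e^{\gamma\tau}\|g\|_{Y,\tau}.$$
By covering, doubling the radius of the cylinders gives equivalent norms.

For small $s_0$, the rescaled cylinders, doubled or not, are star-shaped with respect to balls of a fixed radius. The Sobolev, Poincaré and Gagliardo–Nirenberg–Moser inequalities therefore hold on them with uniform constants. In particular $H^3(Z)\subset L^\infty(Z)$, and for space-time derivatives of total order $|\alpha|+|\alpha'|\le3$,
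$$
\|\partial^\alpha g_1\,\partial^{\alpha'}g_2\|_{L^2}\le C\big(\|g_1\|_{L^\infty}\|g_2\|_{H^3}+\|g_2\|_{L^\infty}\|g_1\|_{H^3}\big). \tag{3.4}
$$

**Lemma 3.1.** *Let $2\le r\le\infty$ and $c>\gamma+3/r$. If $(\partial+c)g=g_1$, then*
$$[g]_{L^2L^r}\le C\big(\|g\|_{L^2L^r,0}+[g_1]_{L^2L^r}\big).$$

*Proof.* Solve the ODE and average over starting times in $[-1,0]$. For $\tau'\in[\tau-1,\tau]$ this gives
$$|g(\tau',y)|\le Ce^{-c\tau}\int_{-1}^0|g(\sigma,y)|\,d\sigma+C\int_{-1}^\tau e^{-c(\tau-\sigma)}|g_1(\sigma,y)|\,d\sigma .$$
For $\sigma\le\tau$, the rescaled $L^r$ norm on $B(y_0,s(\tau))$ is at most $e^{3(\tau-\sigma)/r}$ times that on $B(y_0,s(\sigma))$. Apply Minkowski's inequality and sum over unit time intervals. ∎

### 3.3 The estimate

Fix a $W_\infty$-admissible map $\varphi_*\in C^1(\overline\Omega)$ and put $G_*=D\varphi_*$. Fix a compact neighbourhood $\mathcal K\subset GL_+$ of $G_*(\overline\Omega)$. We impose two conditions on $[-1,T]\times\overline\Omega$:
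$$
|\partial_\tau^j\nabla^i\partial_G^k(V-W_\infty)|+|\partial_\tau^j\nabla^if|\le\epsilon e^{-\gamma\tau}\qquad(G\in\mathcal K,\ \ i+j+k\le6), \tag{3.5}
$$
$$
|G-G_*|+|\Gamma|\le\eta . \tag{3.6}
$$
In (3.5), $G$ is an independent variable. Define
$$X(\tau)=\|q\|_{H^3,\tau}+\|\Gamma\|_{H^3,\tau}+\|\nabla G\|_{H^2,\tau},$$
$$\mathcal N(\tau)=\min\{\eta,X(\tau)\}\,X(\tau)+\epsilon e^{-\gamma\tau}\big(1+X(\tau)\big).$$

**Proposition 3.2.** *Let $0<\gamma<\frac12$. There are $\eta_0,C>0$, and for each $\eta\in(0,\eta_0]$ there is $s_*>0$, with the following property. Let $\psi\in\bigcap_jC^j([-1,T];H^{6-j})$ solve (3.1). Assume (3.5), (3.6), $\epsilon\le\eta$ and $s_0\le s_*$. Then*
$$
[q]_{H^3}\le C\Lambda,\qquad\text{where }\ \Lambda=\|q\|_{H^3,0}+\sup_{0\le\tau\le T}e^{\gamma\tau}\mathcal N(\tau). \tag{3.7}
$$
*If in addition $\gamma<b$, then*
$$
X(\tau)\le C\big(X(0)+\epsilon\big)e^{-\gamma\tau}\qquad(0\le\tau\le T). \tag{3.8}
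$$

Note that $X(0)$ need not be small. In the proof, all constants, including those implied by $\lesssim$, are independent of $T,\eta,\epsilon,s_0$ and the solution.

*Proof.* **Step 1: commuted equations.** Define
$$p=(\partial+1)q,\qquad z=(\partial+1+b)p,\qquad\pi=(\partial+3)z,$$
$$P_0=1,\qquad P_1=\partial+b,\qquad P_2=(\partial+2)P_1,\qquad P_3=(\partial+2+b)P_2 .$$
By (3.3),
$$
P_1\Gamma=\nabla q,\qquad P_2\Gamma=\nabla p,\qquad P_3\Gamma=\nabla z. \tag{3.9}
$$
Again by (3.3), and by differentiating the boundary condition in time,
$$
\nabla\cdot(P_j\partial\Sigma)+f_j=g_j,\qquad(P_j\partial\Sigma)\,n=0\qquad(0\le j\le3). \tag{3.10}
$$
Here
$$g_0=p,\qquad g_1=z,\qquad g_2=\pi,\qquad g_3=(\partial+3+b)\pi,$$
and $f_j$ is a constant linear combination of $f,\partial f,\dots,\partial^{j+1}f$.

Let $A=V''(\tau,y,G)$ and $K=V'_\tau(\tau,y,G)$, where the subscript denotes a partial derivative. Then $\partial\Sigma=A\Gamma+K$. Hence
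$$P_3\partial\Sigma=A\nabla z+R,\qquad R=[P_3,A]\Gamma+P_3K .$$
On the double of a given cylinder $Z(\tau,y_0)$ we also freeze the coefficient:
$$\partial\Sigma=A_0\Gamma+Q,\qquad A_0=W_\infty''\big(G(\tau,y_0)\big),\qquad Q=(A-A_0)\Gamma+K .$$

**Step 2: nonlinear terms.** We claim that, on the doubled cylinder,
$$
\|Q\|_{H^3}+\|R\|_{L^2}+\|\partial R\|_{L^2}+\sum_{j=0}^3\|f_j\|_{H^{3-j}}\lesssim\mathcal N(\tau). \tag{3.11}
$$
Write $m=\min\{\eta,X(\tau)\}$ and $\epsilon_\tau=\epsilon e^{-\gamma\tau}$. Choose $s_*$ so small that $G_*$ oscillates by at most $\eta$ on balls of radius $2s_*$.

By (3.6) and the Poincaré and Sobolev inequalities, both $\Gamma$ and $G-G(\tau,y_0)$ are $O(m)$ in $L^\infty$ and $O(X)$ in $H^3$. We have
$$\partial A=V'''[\Gamma]+V''_\tau,\qquad\partial K=V_\tau''[\Gamma]+V'_{\tau\tau}.$$
The Moser estimates and (3.5) then show that $A-A_0$ and $\partial A$ are $O(m+\epsilon_\tau)$ in $L^\infty$ and $O(X+\epsilon_\tau)$ in $H^3$. They also give
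$$\|K\|_{H^3}+\|\partial K\|_{H^3}\lesssim\epsilon_\tau(1+X).$$
The commutator $[P_3,A]\Gamma$ and its time derivative are linear combinations of $\partial^i(\partial A)\,\partial^l\Gamma$ with $i+l\le3$. Thus (3.4) proves (3.11).

We also have $|A-W_\infty''(G_*)|+|\partial A|\lesssim\eta$ everywhere, and $|A_0-W_\infty''(G_*)|\lesssim\eta$ on the doubled ball. For small $\eta_0$, therefore, $A$ is uniformly coercive and $A_0$ satisfies the hypothesis of (E) uniformly.

**Step 3: the energy estimate.** For $j=3$, (3.10) reads
$$(\partial+3+b)\pi=\nabla\cdot(A\nabla z+R)+f_3,\qquad(A\nabla z+R)n=0 .$$
In addition, $\partial z=\pi-3z$ and $\partial\nabla z=\nabla\pi-4\nabla z$.

Fix $y_0\in\overline\Omega$ and a small $\delta>0$, and put
$$\rho=\frac{\delta|y-y_0|}{s},\qquad\omega=\frac{s^{-3}}{(1+\rho^2)^{2}},\qquad\theta=\frac{4\rho^2}{1+\rho^2}\in[0,4].$$
Then $\partial\omega=(3-\theta)\omega$, $|\nabla\omega|\le2\delta\omega$ and $|\nabla\theta|\lesssim\delta$. Let $w$ be either $\omega$ or $(4+\theta)\omega$. Applying (1.2) to $\sqrt w\,z$ and multiplying by $s^2$ gives
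$$
\int w\,A[\nabla z,\nabla z]\ge c\int w|\nabla z|^2-C(\delta+s^2)\int w\big(|z|^2+|\nabla z|^2\big). \tag{3.12}
$$
These integrals, and the following ones, are over $\Omega$ with measure $dy$. Define
$$E=\int\omega\big(|\pi|^2+|z|^2+A[\nabla z,\nabla z]+2R:\nabla z\big),$$
$$\mathcal E=\int\omega\big(|\pi|^2+|z|^2+|\nabla z|^2\big),\qquad\mathcal R=\int\omega\big(|R|^2+|\partial R|^2+|f_3|^2\big).$$
Differentiate $E$ and integrate by parts once. The boundary term vanishes and the terms containing $\nabla\pi$ cancel, leaving
$$
\begin{aligned}
\partial E+E={}&-\int\omega\Big((2+\theta+2b)|\pi|^2+(2+\theta)|z|^2-2\pi\cdot z+(4+\theta)A[\nabla z,\nabla z]\Big)\\
&+\int\omega\Big((\partial A)[\nabla z,\nabla z]+2(\partial R-\theta R):\nabla z+2f_3\cdot\pi\Big)\\
&-2\int(A\nabla z+R):(\pi\otimes\nabla\omega).
\end{aligned}
$$
By (3.12), the right side is at most $-c\mathcal E+C(\delta+\eta+s^2)\mathcal E+C\sqrt{\mathcal E\mathcal R}$. Fix $\delta$ small, and then take $\eta_0$ and $s_*$ small. We obtain
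$$
\partial E+E\le C\mathcal R,\qquad c\mathcal E-C\mathcal R\le E\le C(\mathcal E+\mathcal R). \tag{3.13}
$$

The function $(1+\delta^2|\xi|^2)^{-2}$ is summable over $\xi\in\mathbb Z^3$. Covering $\Omega$ by balls of radius $s$ and using (3.11), we find, uniformly in $y_0$,
$$\int_{\tau-1}^\tau\mathcal R\lesssim\mathcal N(\tau)^2\le\Lambda^2e^{-2\gamma\tau},\qquad\int_{-1}^0\mathcal E\lesssim\|q\|_{H^3,0}^2\le\Lambda^2 .$$
Integrate the differential inequality in (3.13) and average over starting times in $[-1,0]$. Since $2\gamma<1$, we get $E(\tau)\le C\Lambda^2e^{-2\gamma\tau}$ for $\tau\ge0$. The lower bound in (3.13) then gives $\int_{\tau-1}^\tau\mathcal E\lesssim\Lambda^2e^{-2\gamma\tau}$. Since $\omega\ge cs^{-3}$ on $Z(\tau,y_0)$,
$$
[z]_{H^1}\lesssim\Lambda . \tag{3.14}
$$

**Step 4: recovery of $q$.** By Sobolev embedding, $[z]_{L^2L^6}\lesssim\Lambda$. Apply Lemma 3.1 with $r=6$ to $(\partial+1+b)p=z$ and then to $(\partial+1)q=p$. This is allowed because $1>\gamma+\frac12$. It gives
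$$[p]_{L^2L^6}+[q]_{L^2L^6}\lesssim\Lambda .$$
On each doubled cylinder, (3.9) and (3.10) with $j=2,1$ give
$$\nabla\cdot(A_0\nabla p+P_2Q)=\pi-f_2,\qquad\nabla\cdot(A_0\nabla q+P_1Q)=z-f_1,$$
with the corresponding conormal boundary conditions. At each time, apply (2.1) with $k=1$ to the first equation and with $k=2$ to the second. Square and integrate in time. By (3.11) and (3.14),
$$[p]_{L^2H^2}+[q]_{L^2H^3}\lesssim\Lambda .$$
The identities $\partial q=p-q$ and $\partial p=z-(1+b)p$ control the remaining derivatives of $q$ of order at most three. This proves (3.7).

**Step 5: recovery of $\Gamma$ and $\nabla G$.** Now let $\gamma<b$. By (3.7) and Sobolev embedding, $[\nabla q]_{L^2L^\infty}\lesssim\Lambda$. Lemma 3.1 with $r=\infty$, applied to $(\partial+b)\Gamma=\nabla q$, gives
$$[\Gamma]_{L^2L^\infty}\lesssim X(0)+\Lambda .$$
We have $\Gamma=\nabla(s^{-1}\partial\psi)$, and (3.10) with $j=0$ reads $\nabla\cdot(A_0\Gamma+Q)=p-f_0$. Subtract from $s^{-1}\partial\psi$ its mean on the doubled ball. Then (2.1) with $k=3$ and the Poincaré inequality bound $[\Gamma]_{L^2H^3}$. Time derivatives are controlled by $\partial\Gamma=\nabla q-b\Gamma$. Thus
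$$[\Gamma]_{H^3}\lesssim X(0)+\Lambda .$$

Next, $(\partial+k)\nabla^kG=\nabla^k\Gamma$. Apply Lemma 3.1 with $r=6$ for $k=1$, and with $r=2$ for $k=2,3$. Its hypothesis holds in each case because $\gamma<\frac12$. Using $\partial\nabla G=\nabla\Gamma-\nabla G$ for the time derivatives, we get $[\nabla G]_{H^2}\lesssim X(0)+\Lambda$.

The number $X^*=\sup_{[0,T]}e^{\gamma\tau}X(\tau)$ is finite. We have shown that
$$X^*\le C\big(X(0)+\Lambda\big)\le C\big(X(0)+\epsilon+(\eta+\epsilon)X^*\big).$$
For small $\eta_0$ the last term can be absorbed, which proves (3.8). ∎

**Corollary 3.3.** *Fix $0<\gamma<\min\{\frac12,b\}$, and fix $\eta$ and $s_*$ as in Proposition 3.2. Let $s_0\le s_*$, let (3.5) hold on $[-1,\infty)$, and let $\psi$ solve (3.1) on $[-1,0]$. Put*
$$\epsilon_1=X(0)+\epsilon+\|G-G_*\|_{L^\infty([-1,0]\times\Omega)} .$$
*If $\epsilon_1$ is below a threshold independent of $s_0$, then $\psi$ extends to $[-1,\infty)$, satisfies (3.6), and*
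$$
X(\tau)\le C\epsilon_1e^{-\gamma\tau},\qquad|G-G_*|+|Dx_t-G_*|\le C\epsilon_1 . \tag{3.15}
$$
*If $V=W^t$ and $f=0$ from some time on, then from that time on $x=t\psi$ is a free expansion, up to a translation of time, and $\|x_t-v_\infty\|_{C^1}=O(t^{-\gamma/b})$.*

*Proof.* As long as (3.6) holds, (3.8) and Sobolev embedding give $|\Gamma|\le C\epsilon_1e^{-\gamma\tau}$. Integration gives $|G-G_*|\le C\epsilon_1$. For small $\epsilon_1$ this strictly improves (3.6).

On a bounded time interval, (3.8) bounds $\Gamma$ in $L^2_\tau H^3(\Omega)$. Hence $G$ is bounded in $H^3(\Omega)\subset W^{1,\infty}(\Omega)$. With the bound on $\Gamma$ and the equation, this bounds all second derivatives of $x$. By (L) the solution is global. Since $Dx_t=G+\Gamma/b$, (3.15) follows.

The same formula shows that $Dx_t$ converges uniformly, at the rate $e^{-\gamma\tau}=(t/t_0)^{-\gamma/b}$. Once (1.1) holds, $\int_\Omega x_t$ is constant, so $x_t$ converges in $C^1$ at this rate. Finally, $W''(Dx)=t^{h-2}(W^t)''(G)$. Thus (3.5) and (3.15) show that $x(t)$ is $W$-admissible and $v_\infty$ is $W_\infty$-admissible. ∎

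## 4. Proofs of Theorems 1 and 3

We have $\partial_\tau W^t=b\,(G\cdot\partial_G-h)(W^t-W_\infty)$. Therefore (H) implies (3.5) for $V=W^t$ and $f=0$ whenever $\gamma\le b\kappa$, with $\epsilon=Ct_0^{-\kappa}$. For homogeneous $W$ we may take $\epsilon=0$. Fix $0<\gamma<\min\{\frac12,b,b\kappa\}$.

**Proof of Theorem 1.** Take $\varphi_*$ to be the limiting velocity of $\bar x$. Since $D\bar x_t\to G_*$ uniformly, also $D\bar x/t\to G_*$ uniformly. By (3.2), $\bar\Gamma\to0$ uniformly. So for large $t_0$, Proposition 3.2 applies to $\bar x$ on every interval $[-1,T]$. It gives $\bar X(\tau)\to0$.

As functions of $t$, the quantities $s$ and $X$ do not depend on $t_0$. We may therefore increase $t_0$ until the number $\epsilon_1$ of Corollary 3.3 is as small as we please for $\bar x$. That corollary gives the rate $t^{-\gamma/b}$. Since $1/(2b)=|h|/4$, every rate stated in the theorem is obtained.

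Fix such a $t_0$. By Lemma 2.1, data at a small distance $d$ from those of $\bar x$ generate a solution $x$ on $[0,t_0]$ with $\|x_t-\bar x_t\|_{C^1}\le C(t_0)d$. By (3.2), the norm $U$ in that lemma also controls the difference between the values of $\epsilon_1$ for $x$ and for $\bar x$.

For small $d$, Corollary 3.3 thus shows that $x$ is a free expansion. For $t\ge t_0$, both $Dx_t$ and $D\bar x_t$ satisfy (3.15), and the mean of $x_t-\bar x_t$ is a constant of size $O(d)$. Choosing first $t_0$ large and then $d$ small gives $\sup_t\|x_t-\bar x_t\|_{C^1}<\varepsilon$. ∎

**Proof of Theorem 3.** We produce compatible data by switching off an artificial force. Take $\varphi_*=\varphi$. Let $\chi(\tau)$ be smooth, equal to $1$ for $\tau\le0$ and to $0$ for $\tau\ge1$. Put
$$V=\chi W_\infty+(1-\chi)W^t,\qquad f=-\chi\,s\operatorname{div}W_\infty'(D\varphi).$$
Then $\psi=\varphi$ solves (3.1) on $[-1,0]$, so its data at $\tau=0$ are compatible to all orders. On this interval $q=0$ and $\Gamma=0$, so $X(0)\le Cs_0$. Condition (3.5) holds with $\epsilon\le C(s_0+t_0^{-\kappa})$.

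Thus $\epsilon_1\to0$ as $t_0\to\infty$. Corollary 3.3 and (L) give a smooth global solution. For $\tau\ge1$ it is a free expansion, with $\|Dv_\infty-D\varphi\|_{L^\infty}\le C\epsilon_1$. Translate time, and add a constant velocity so that $v_\infty$ and $\varphi$ have the same mean. The final assertion follows from Theorem 1. ∎

## 5. Separable motions

Let $W$ be homogeneous of degree $h$. Then $a(t)\varphi(y)$ solves (1.1) if
$$
\ddot a=\mu a^{h-1},\qquad\operatorname{div}W'(D\varphi)=\mu\varphi,\qquad W'(D\varphi)n=0 . \tag{5.1}
$$
The ODE is analysed in [S3, Lemma 4.1]. If $h<0<\mu$, every positive solution is global and $\dot a$ has a positive limit. If $h>3$ and $\mu<0$, every positive solution reaches zero in finite time.

In the first case $x_t=\dot a\varphi$ converges. Hence $a\varphi$ is a free expansion as soon as $\varphi$ is admissible and belongs to $H^6$.

**Proof of Corollary 2.** Write $W=(\det F)^{h/3}\widehat W$. The function $\widehat W$ is objective, isotropic and homogeneous of degree zero, so $\widehat W'=0$ on $\mathbb R_+SO(3)$. Its Hessian at $I$ therefore depends only on $E^\circ$, and by isotropy it is a multiple of $|E^\circ|^2$. Testing with $E=\operatorname{diag}(\frac23,-\frac13,-\frac13)$ gives
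$$W''(I)[E,E]=\tfrac32\beta|E^\circ|^2+O(|E|^2),$$
with an implied constant depending only on $h$.

Together with the bound on $W'''$, this shows that $W'$, $W''$ and $W'''$ are $O(\beta)$ on $|F-I|\le\frac12$ when $\beta\ge1$. So the radial restriction of $W$ lies in Sideris's class $\mathcal C(M)$, with $M=M(h,M_0)$.

In [S3, Theorem 9.1] and its proof, the radius $r_0$ of the fixed-point ball may be any sufficiently small number, provided $\beta\ge7|h|/r_0$. The resulting profile is a $C^2$ orientation-preserving embedding, with $\mu>0$ and $|D\varphi-I|\le Cr_0$. Hence
$$\beta^{-1}W''(D\varphi)[E,E]\ge\tfrac32|E^\circ|^2-C(\beta^{-1}+M_0r_0)|E|^2 .$$
By (2.2), $\varphi$ is admissible when $r_0$ is small and $\beta$ is large. It is smooth by elliptic regularity. ∎

**Proof of Theorem 4.** We use a Lyapunov–Schmidt reduction onto the Möbius maps, in the variational form of [AB]. Put $W_1=(\det F)^{h/3}$ and $\nu=1/\beta$. Write $\langle\varphi\rangle$ for the mean of $\varphi$ over $\Omega$, and define
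$$M(\varphi)=\int_\Omega|\varphi-\langle\varphi\rangle|^2,\qquad I_j(\varphi)=M(\varphi)^{-h/2}\int_\Omega W_j(D\varphi),\qquad I^\nu=I_0+\nu I_1 .$$
These functionals $I_j$ are invariant under the similarities $\varphi\mapsto\lambda O\varphi+c$. A critical point of $I^\nu$ with mean zero solves the boundary value problem in (5.1) with
$$\mu=-h\,M(\varphi)^{-1}\int_\Omega W(D\varphi),$$
which has the sign of $-h$. So for the existence statements it suffices to find an admissible critical point in $H^6$.

*Step 1: the limiting problem.* Let $\mathcal M$ be the manifold of orientation-preserving Möbius maps $m$ whose pole $p=m^{-1}(\infty)$ lies in $\mathcal P=(\mathbb R^3\cup\{\infty\})\setminus\overline\Omega$. The map $m\mapsto p$ is a fibre bundle whose fibres are the similarity orbits. Hence $I_1(m)=\iota(p)$ for a continuous function $\iota$ on $\mathcal P$. For finite $p$, taking $m$ to be a reflected inversion gives
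$$\iota(p)=M_p^{-h/2}\int_\Omega|y-p|^{-2h}dy,\qquad M_p=\int_\Omega\frac{dy}{|y-p|^2}-\frac1{|\Omega|}\Big|\int_\Omega\frac{y-p}{|y-p|^2}\,dy\Big|^2 .$$
The function $M_p$ is positive and continuous up to $\partial\Omega$. We claim that
$$
\liminf_{p\to\partial\Omega}\iota(p)>\inf_{\mathcal P}\iota . \tag{5.2}
$$
If $h>3$, then $\iota(p)\to\infty$ as $p\to\partial\Omega$, and the claim follows.

If $h<0$, then $\iota$ extends continuously to $\partial\Omega$. Fix $p_0\in\partial\Omega$ and put $p=p_0+r\,n(p_0)$. As $r\downarrow0$,
$$\frac d{dr}\int_\Omega\frac{dy}{|y-p|^2}=-\int_{\partial\Omega}\frac{n(p_0)\cdot n(y)}{|y-p|^2}\,dS(y)\longrightarrow-\infty .$$
The other two integrals in $\iota$ have bounded derivatives, since $|y|^{-2}$ and $|y|^{2|h|-1}$ are locally integrable in $\mathbb R^3$. Thus $\iota(p)<\iota(p_0)$ for small $r>0$. Compactness of $\partial\Omega$ gives (5.2).

Choose $c_0$ strictly between the two sides of (5.2). Then $\{\iota\le c_0\}$ is a compact subset of $\mathcal P$. From now on $m$ ranges over a compact neighbourhood of the compact set
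$$\{m\in\mathcal M:\ \iota(p)\le c_0,\ \langle m\rangle=0,\ M(m)=1\}.$$

*Step 2: nondegeneracy.* Since $Dm\in\mathbb R_+SO(3)$, both $W_0(Dm)$ and $W_0'(Dm)$ vanish. Hence $dI_0(m)=0$ and
$$d^2I_0(m)[\xi,\xi]=M(m)^{-h/2}\int_\Omega W_0''(Dm)[D\xi,D\xi]\ge c\int_\Omega\big|\big(D\xi\,(Dm)^{-1}\big)^\circ\big|^2 .$$
Apply (K) to $\xi\circ m^{-1}$ on $m(\Omega)$. It follows that $W_0''(Dm)$ is coercive and that the kernel of this quadratic form is $T_m\mathcal M$.

*Step 3: reduction.* After integration by parts, $dI^\nu(\varphi)$ is a pair consisting of an interior term and a boundary term. It defines a smooth map from an open subset of $H^6(\Omega)$ into $H^4(\Omega)\times H^{9/2}(\partial\Omega)$. Consider the equation
$$
dI^\nu(m+\xi)=(k,\cdot)_{L^2},\qquad\xi\perp_{L^2}T_m\mathcal M,\qquad k\in T_m\mathcal M . \tag{5.3}
$$
By Step 2, the Fredholm alternative and elliptic regularity, its linearization in $(\xi,k)$ at $\nu=0$, $\xi=0$, $k=0$ is an isomorphism. The implicit function theorem gives a unique small solution $(\xi_\nu(m),k_\nu(m))$. It is $O(\nu)$, together with its derivative in $m$.

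By uniqueness, $m\mapsto m+\xi_\nu(m)$ commutes with similarities. Hence
$$\nu^{-1}I^\nu\big(m+\xi_\nu(m)\big)=\iota(p)+O(\nu)$$
depends only on $p$. For small $\nu$, its minimum over $\{\iota\le c_0\}$ is attained in the open set $\{\iota<c_0\}$. At a corresponding normalized $m$, differentiation and (5.3) give
$$\big(k,\ \zeta+d\xi_\nu(m)\zeta\big)_{L^2}=0\qquad\text{for all }\zeta\in T_m\mathcal M .$$
Taking $\zeta=k$ shows that $k=0$. So $\varphi=m+\xi_\nu(m)$ is a critical point of $I^\nu$.

The map $\varphi$ is $O(\nu)$-close to $m$ in $C^1$, and $\nu W''(D\varphi)=W_0''(Dm)+O(\nu)$. It is therefore admissible for large $\beta$. Subtracting its mean proves (a) and the first assertion of (b).

*Step 4: collapse to a point is not generic.* The energy $\mathsf E=\int(\frac12|x_t|^2+W(Dx))$ is conserved. By objectivity, so is the angular momentum $\mathsf L=\int(x-\langle x\rangle)\times x_t$. Since $W\ge0$,
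$$|\mathsf L|^2\le2\mathsf E\,M(x(t))\le2\mathsf E\,|\Omega|\,\big(\operatorname{diam}x(t,\Omega)\big)^2 .$$
Collapse to a point therefore requires $\mathsf L=0$. The set $\{\mathsf L\ne0\}$ is open in $\mathcal D$. It is also dense: adding a $C_c^\infty(\Omega)$ field to $x_1$ preserves compatibility, and an arbitrarily small such field can change $\mathsf L$. ∎

## 6. The boundary layer

In this section $W=W_\infty$. Note that $2b=4/|h|$.

**Proof of Theorem 5(a).** As in the proof of Theorem 1, Proposition 3.2 applies for large $t_0$, now with $\epsilon=0$. Constants in this proof may depend on the solution.

Use (3.8) with $\gamma=\alpha/2<b$. It gives $\mathcal N\le X^2\le Ce^{-\alpha\tau}$. Then (3.7) with $\gamma=\alpha$ gives $\|q\|_{H^3,\tau}\le Cs(\tau)^\alpha$.

Let $y,y'\in\overline\Omega$ and $\ell=|y-y'|$. Since $H^2\subset C^{1/2}$ in three dimensions,
$$\int_{\tau-1}^\tau|\nabla q(\sigma,y)-\nabla q(\sigma,y')|\,d\sigma\le Cs(\tau)^\alpha\min\big\{1,(\ell/s(\tau))^{1/2}\big\}.$$
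The sum over $\tau=1,2,\dots$ is at most $C\ell^\alpha$, because $0<\alpha<\frac12$. Integrating $\partial(\partial+b)G=\nabla q$ from $\tau=0$, where $G$ and $\Gamma$ are Lipschitz, gives $|G(\tau,y)-G(\tau,y')|\le C\ell^\alpha$ for all $\tau\ge0$. ∎

**Proof of Theorem 5(b).** We give the body a slight spin. Free motion would give $G=G_\infty+t^{-1}\widetilde G$ for a fixed matrix field $\widetilde G$. For a spinning body this violates the nonlinear boundary condition at order $t^{-2}$, and the correction must take place within distance $s$ of the boundary.

*Step 1: choice of the spin.* Fix $y_0\in\partial\Omega$ and put $F=D\varphi(y_0)$. For every skew matrix $\Theta$, objectivity gives $W'(e^{r\Theta}F)n=e^{r\Theta}W'(F)n=0$. Differentiating once and twice in $r$ gives
$$W''(F)[\Theta F]\,n=0,\qquad W'''(F)[\Theta F,\Theta F]\,n=-W''(F)[\Theta^2F]\,n .$$
Skew matrices and their squares span $\mathbb R^{3\times3}$. If the last expression vanished for every $\Theta$, we would have $W''(F)[E]n=0$ for all $E$. This contradicts the strict Legendre–Hadamard inequality, which follows from (1.2). So we can fix $\Theta$ with
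$$
W'''(F)[\Theta F,\Theta F]\,n\ne0 . \tag{6.1}
$$

*Step 2: construction.* Let $\lambda>0$ be small and choose $t_0$ so that $s_0=\lambda^2$. Put
$$L(\tau)=I+\lambda e^{-b\tau}\Theta,\qquad \Xi(\tau,y)=W'(LD\varphi)-LW'(D\varphi).$$
By objectivity the term linear in $\lambda$ cancels, so $\Xi=O(\lambda^2)$ with all derivatives. With $\chi$ as in Section 4, set
$$V=W(G)-\chi\,\Xi:G,\qquad f=-\chi\,sL\operatorname{div}W'(D\varphi).$$
Then $\psi=L\varphi$ solves (3.1) on $[-1,0]$, with $q=0$ and $X(0)=O(\lambda)$. Condition (3.5) holds for each fixed $\gamma$ with $\epsilon=O(\lambda^2)$.

Since $h<-4$, we have $b<\frac12$. Choose $\gamma<b<\gamma'<\min\{2\gamma,\frac12\}$, and take $\eta$ small enough for both exponents. Corollary 3.3, with $\varphi_*=\varphi$, gives a smooth global solution with $X\le C\lambda e^{-\gamma\tau}$. For $\tau\ge1$ it is a free expansion with $Dv_\infty=D\varphi+O(\lambda)$, so it can serve in Theorem 3.

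Estimate (3.7) with exponent $\gamma'$ now gives $\|q\|_{H^3,\tau}\le C\lambda^2e^{-\gamma'\tau}$. We have $\partial(e^{b\tau}\Gamma)=e^{b\tau}\nabla q$ and $\gamma'>b$. Hence $e^{b\tau}\Gamma$ converges uniformly to $\Gamma(0)+O(\lambda^2)$. It follows that
$$G=G_\infty+e^{-b\tau}G_1+o(e^{-b\tau}),\qquad G_\infty=D\varphi+O(\lambda),\qquad G_1=\lambda\Theta D\varphi+O(\lambda^2).$$
By (6.1), we may fix $\lambda$ so small that $w:=W'''(G_\infty)[G_1,G_1]\,n\ne0$ at $y_0$.

*Step 3: a lower bound from the boundary condition.* At $y_0$, Taylor expansion gives
$$0=W'(G)n=W'(G_\infty)n+W''(G_\infty)[G-G_\infty]\,n+\tfrac12e^{-2b\tau}w+o(e^{-2b\tau}).$$
Apply the difference operator
$$\mathsf Tg(\tau)=g(\tau+2)-(1+e^{-b})g(\tau+1)+e^{-b}g(\tau).$$
It annihilates $1$ and $e^{-b\tau}$, and it multiplies $e^{-2b\tau}$ by a nonzero constant. Hence, for large $\tau$,
$$
|\mathsf TG(\tau,y_0)|\ge ce^{-2b\tau}. \tag{6.2}
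$$

*Step 4: an upper bound from the equation.* Let $\ell=s(\tau)$, and let $S_\tau$ be the supremum of the $C^\alpha$ seminorm of $G$ over the times $[\tau,\tau+2]$. Choose a smooth $\zeta\ge0$ supported in $B(y_0-\ell n,\ell/2)\subset\Omega$, with $\int\zeta=1$ and $\int|D^2\zeta|\le C\ell^{-2}$. On $[\tau,\tau+2]$ put $g=\int\zeta G\,dy$. Then
$$|g-G(\cdot,y_0)|\le CS_\tau\ell^\alpha .$$
We have $\partial(\partial+b)G=s^2D\operatorname{div}W'(G)$. Subtract $W'(G(\cdot,y_0))$ from the stress and move both derivatives onto $\zeta$. Since $s\le\ell$ on this time interval, we get $|\partial(\partial+b)g|\le CS_\tau\ell^\alpha$.

The operator $\mathsf T$ annihilates the kernel of $\partial(\partial+b)$. Variation of constants therefore gives $|\mathsf Tg(\tau)|\le CS_\tau\ell^\alpha$, and so
$$|\mathsf TG(\tau,y_0)|\le CS_\tau\, s(\tau)^\alpha .$$
Comparison with (6.2) yields $S_\tau\ge ce^{(\alpha-2b)\tau}=c\,(t/t_0)^{\alpha|h|/2-2}$ for all large $\tau$. This proves the assertion. ∎
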